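# Multiplicity one and dichotomy for twisted Fourier–Jacobi models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sun proved that the Weil representation of $\mathrm U(V)$ pairs in at most one way with an irreducible representation of $\mathrm U(V)\times \mathrm U(V)$. We prove the same for $\mathrm U(V\otimes_FK)$, where $K$ is any quadratic étale algebra over any local field $F$ of characteristic zero. This is the multiplicity one part of the twisted Gan–Gross–Prasad conjecture. We prove more than was conjectured: for every irreducible representation, the multiplicities summed over all $V$ total at most one. Over $\mathbb R$ we show that the total is exactly one for generic representations.

## 1. Introduction

Let $F$ be a local field of characteristic zero. Let $E$ and $K$ be quadratic étale $F$-algebras, and let $\tau$ be the nontrivial automorphism of $E/F$. Fix a nontrivial unitary character $\psi$ of $F$, and a unitary character $\mu$ of $E^\times$ restricting on $F^\times$ to the quadratic character of $E/F$.

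Let $V$ be a nondegenerate skew-Hermitian space over $E$. The group $\mathrm U(V)$ has a smooth Weil representation $\omega_V=\omega_{V,\psi,\mu}$. It is a subgroup of $\mathrm U(V_K)$, where $V_K=V\otimes_FK$. For an irreducible representation $\Pi$ of $\mathrm U(V_K)$, put
$$m_V(\Pi)=\dim\operatorname{Hom}_{\mathrm U(V)}(\Pi\otimes\omega_V,\mathbb C).$$
Irreducible representations are smooth and admissible. When $F$ is archimedean they are Casselman–Wallach representations, tensor products are completed, and functionals are continuous.

### Previous results

For $K=F\times F$ and $F$ $p$-adic, the bound $m_V(\Pi)\le1$ is the general linear and unitary case of Sun's theorem [S, Theorem B], which builds on [AGRS]. The archimedean version is due to Sun and Zhu [SZ1], and the version in odd positive characteristic to Mezer [Me]. The case where $E$ is split and $K$ is a field (Asai periods) is treated in [VGK].

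Suppose that $E$ and $K$ are both fields. Gan, Gross and Prasad conjectured that the multiplicity is at most one for every irreducible $\Pi$ [GGP, first parts of Conjectures 2.1 and 8.3]. They also conjectured that the sum over all $V$ and over a generic $L$-packet is one. The known cases are as follows.

- Rank at most two, unitary principal series and Steinberg representations are treated in [GGP].
- Chen and Gan [CG] treat certain tempered packets.
- Le [Le1, Le2] proves the conjectures for **tempered** representations over $p$-adic fields of **odd residue characteristic**. This is the strongest result I know of.

The formulation in [GGP] uses $\operatorname{Hom}_{\mathrm U(V)}(\Pi,\omega_{V,\psi,\mu})$. This space embeds in $\operatorname{Hom}_{\mathrm U(V)}(\Pi\otimes\omega_{V,\bar\psi,\bar\mu},\mathbb C)$, so our upper bounds apply to it.

### New results

**Theorem A.** *Let $G=\mathrm U((V_0)_K)$ for a skew-Hermitian space $V_0$ of rank $n$. For every irreducible representation $\Pi$ of $G$,*
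$$\sum_V m_V(\Pi)\le 1,$$
*where $V$ runs over the isometry classes of skew-Hermitian spaces with $V_K\cong (V_0)_K$.*

If $K$ is a field, the sum is over all spaces of rank $n$. Theorem A proves the conjectured bound with no hypothesis on $\Pi$, in every residue characteristic, and over $\mathbb R$. It also shows that at most one $V$ contributes, which the cited conjectures assert only for generic parameters.

Now let $F=\mathbb R$ and $E=K=\mathbb C$, so that the pairs are $\mathrm U(p,q)\subset\mathrm{GL}_n(\mathbb C)$. For a character $\chi$ of $\mathbb C^\times$, exactly one skew-Hermitian line $V(\chi)$ has $m_{V(\chi)}(\chi)=1$; see (W4) below. Every irreducible generic representation of $\mathrm{GL}_n(\mathbb C)$ is a principal series $\chi_1\times\dots\times\chi_n$.

**Theorem B.** *If $\Pi=\chi_1\times\dots\times\chi_n$ is irreducible, then $m_V(\Pi)=1$ for $V=\bigoplus_iV(\chi_i)$, and $m_V(\Pi)=0$ for every other $V$.*

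This is the real case of [GGP, Conjecture 2.1(ii)], with multiplicities defined as above. I do not address existence of functionals over $p$-adic fields. The symplectic case of Sun's theorem has no direct twisted analogue, as observed in [GGP, §2].

### Method

We use a Gelfand–Kazhdan argument with vector-valued distributions, as is done in [VGK]. Harish-Chandra descent leads to distributions on a unitary Lie algebra with coefficients in $\omega_W\otimes\overline{\omega_{W^a}}$, where $W^a$ is $W$ with its form scaled by $a$.

If $a$ is a norm, the required statement is the linear theorem of [AGRS, S, SZ1]. The new case is that of a non-norm. There an anisotropic quadratic form controls the exponents of the coefficients, and the Fourier homogeneity method used in [AGRS, SZ1] can be applied.

## 2. Weil representations and transposition

Forms are linear in the first variable. Fix $j\in E^\times$ with $j^\tau=-j$. Let $\mathfrak p(V)$ be the space of self-adjoint endomorphisms of $V$, so that $j\,\mathfrak p(V)$ is the Lie algebra of $\mathrm U(V)$. For invertible $a\in\mathfrak p(V)$, let $V^a$ be $V$ with the form $\langle au,v\rangle$.

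Let $\rho_V(u)$, $u\in V$, be the operators of the smooth Heisenberg representation attached to $\psi$ and $\operatorname{tr}_{E/F}\langle\,,\rangle$. The representation $\omega_V$ acts on the same space, with $\omega_V(h)\rho_V(u)\omega_V(h)^{-1}=\rho_V(hu)$.

We recall its normalization [Ku, HKS]. Suppose first that $V$ is hyperbolic, that is, has a Lagrangian $X$ which is a free $E$-submodule. Let $\ell_X$ span the line of $\rho_V(X)$-invariant functionals. Then
$$\ell_X\circ\omega_V(p)=\mu(\det p|_X)\,\bigl|\det p|_X\bigr|_E^{1/2}\,\ell_X\qquad\text{whenever }pX=X. \tag{1}$$
This determines $\omega_V$, because a character of $\mathrm U(V)$ trivial on a parabolic subgroup is trivial. For general $V$, one defines $\omega_V$ by $\omega_{V\oplus V^{-1}}(h\oplus1)=\omega_V(h)\otimes1$.

An *anti-isometry* $\alpha:V\to V'$ is a $\tau$-semilinear bijection with $\langle\alpha u,\alpha v\rangle'=\langle v,u\rangle$. By the Stone–von Neumann theorem there is an anti-unitary operator $A$ with $A\rho_V(u)=\rho_{V'}(\alpha u)A$. It is unique up to a scalar of modulus one. We say that $A$ *implements* $\alpha$.

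Conjugating coordinates in an orthogonal basis gives an anti-isometry $\delta:V\to V$ with $\delta^2=1$. Hence anti-isometric spaces are isometric. The $\pm1$-eigenspaces of $\delta$ are complementary Lagrangians over $F$. In the corresponding Schrödinger model, complex conjugation implements $\delta$. Thus $\delta$ is implemented by an operator with $A^2=1$.

We use four properties.

**(W1)** The restriction of $\omega_{V_1\oplus V_2}$ to $\mathrm U(V_1)\times\mathrm U(V_2)$ is $\omega_{V_1}\otimes\omega_{V_2}$.

**(W2)** Let $F'/F$ be a finite extension and $W$ a skew-Hermitian space over $E'=E\otimes F'$. Let $V$ be $W$ with the form $\operatorname{tr}_{E'/E}\langle\,,\rangle$. Then $\omega_V|_{\mathrm U(W)}$ is the Weil representation of $\mathrm U(W)$ for $\psi\circ\operatorname{tr}_{F'/F}$ and $\mu\circ N_{E'/E}$.

**(W3)** If $A$ implements $\alpha:V\to V'$, then $A\,\omega_V(h)A^{-1}=\omega_{V'}(\alpha h\alpha^{-1})$.

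For hyperbolic spaces these three follow from (1). For (W2) use $\det_E=N_{E'/E}\circ\det_{E'}$, and for (W3) use $\mu(z^\tau)=\overline{\mu(z)}$. The general case follows by passing to $V\oplus V^{-1}$.

**(W4)** If $E$ is a field, $W$ is a line, and $a\in F^\times$ is not a norm, then $\omega_W$ and $\omega_{W^a}$ have no character of $\mathrm U(1)$ in common.

For $p$-adic $F$, this is the rank one theta dichotomy of Moen and Rogawski; see [GGP, §3.1]. For $F=\mathbb R$, the weights of the Hermite functions for the two lines are $m+\frac12+\mathbb Z_{\ge0}$ and $m-\frac12-\mathbb Z_{\ge0}$. The shift $m\in\frac12+\mathbb Z$ is the same for both by (W1), since $\omega_{W\oplus W^{-1}}$ is the metaplectic representation twisted by a power of the determinant. These two sets partition $\mathbb Z$.

### The transposition operator

Put $\Omega=\omega_V\otimes\overline{\omega_{V'}}$. Let $\alpha:V\to V'$ and $\alpha':V'\to V$ be anti-isometries. Choose $A$ implementing $\alpha$, and define $A'$ by $A'A=\omega_V(\alpha'\alpha)$. Then $A'$ implements $\alpha'$. Set
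$$t_{\alpha,\alpha'}(\phi\otimes\overline{\phi'})=A'\phi'\otimes\overline{A\phi}.$$
This is a linear automorphism of $\Omega$. It does not depend on $A$: replacing $A$ by $cA$ with $|c|=1$ replaces $A'$ by $cA'$.

By (W1) and (W2), this construction is compatible with orthogonal sums and with restriction of scalars. By (W3), for $h\in\mathrm U(V)$ and $h'\in\mathrm U(V')$,
$$t_{\alpha h,\alpha'h'}=t_{\alpha,\alpha'}\,\Omega(h,h')=\Omega(\alpha'h'\alpha'^{-1},\alpha h\alpha^{-1})\,t_{\alpha,\alpha'}. \tag{2}$$

## 3. Slices

We identify smooth varieties with their $F$-points. Let $\mathcal S(Z)$ be the Schwartz space of $Z$, which is $C_c^\infty(Z)$ for $p$-adic $F$.

Let a reductive group $\mathbf H$ act on $Z$. In our applications $Z$ is a vector space or a group torsor, with an $\mathbf H$-invariant Haar measure. Let $\Omega$ be a representation of $\mathbf H$ of the type in §2. Then $\mathbf H$ acts on $\mathcal S(Z,\Omega)=\mathcal S(Z)\otimes\Omega$ by $(hf)(z)=\Omega(h)f(h^{-1}z)$. Write $\mathcal D(Z,\Omega)^{\mathbf H}$ for the space of invariant functionals. Their supports are closed invariant subsets of $Z$.

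A *symmetry* $\mathbf t=(\sigma,t)$ consists of automorphisms $\sigma$ of $Z$ and $t$ of $\Omega$ that twist the action by the same automorphism of $\mathbf H$. It acts on test functions by $(\mathbf tf)(\sigma z)=tf(z)$. We require it to preserve the Haar measures of $Z$ and $\mathbf H$. This will be automatic below: our symmetries scale these measures by constants, and their squares act on $Z$ and $\mathbf H$ as elements of $\mathbf H$.

The following is a form of Harish-Chandra's descent.

**Lemma 1.** *Let $M\subset\mathbf H$ be a reductive subgroup acting linearly on a vector space $\mathfrak q$ and preserving its Haar measure. Let $\gamma:\mathfrak q\dashrightarrow Z$ be an $M$-equivariant rational map, regular at $0$ and transversal there to the orbit of $\gamma(0)$. There is a linear map*
$$\mathcal D(Z,\Omega)^{\mathbf H}\to\mathcal D(\mathfrak q,\Omega)^M,\qquad T\mapsto T^\flat,$$
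*such that $T^\flat=0$ implies $\gamma(0)\notin\operatorname{supp}T$.*

*Suppose moreover that $\mathbf t=(\sigma,t)$ is a symmetry preserving $M$. Suppose that $\mathbf t_0=(\sigma_0,t)$ is a linear symmetry of $\mathfrak q$ with $\sigma\gamma=\gamma\sigma_0$, and that $\sigma_0^2$ acts as an element of $M$. Then we can arrange that $(T\circ\mathbf t)^\flat=T^\flat\circ\mathbf t_0$.*

*Proof.* The locus where $\gamma$ is not regular, or not transversal to the orbits, is Zariski closed and $M$-stable, and misses $0$. Since $M$ is reductive, some invariant polynomial $J$ with $J(0)=1$ vanishes on it. In the second situation, replace $J$ by $J\cdot(J\circ\sigma_0)$, which is also $\sigma_0$-invariant.

Put $U=\{J\ne0\}$. The map $\pi:\mathbf H\times U\to Z$, $(h,z)\mapsto h\gamma(z)$, is a submersion. Integration along its fibres, denoted $\pi_*$, is continuous on Schwartz spaces [AG, Appendix B]. Choose $u\in C_c^\infty(\mathbf H)$ of integral one, and $\varrho\in C_c^\infty(F^\times)$ equal to one near $1$. Define
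$$T^\flat(f)=T\Bigl(\pi_*\bigl[(h,z)\mapsto u(h)\,\varrho(J(z))\,\Omega(h)f(z)\bigr]\Bigr).$$
As a function of $u$, the right side is a left-invariant distribution on $\mathbf H$. So it depends only on $\int u$. Changes of variables now give the $M$-invariance of $T^\flat$ and the compatibility with $\mathbf t$.

Let $U_1$ be an open neighbourhood of $0$ on which $\varrho\circ J=1$. The functions $u(h)\Omega(h)f(z)$, with $u$ arbitrary and $f\in C_c^\infty(U_1,\Omega)$, span a dense subspace of $C_c^\infty(\mathbf H\times U_1,\Omega)$. In the $p$-adic case they span the whole space. Hence $T^\flat=0$ implies that $T$ vanishes on the open set $\pi(\mathbf H\times U_1)$. ∎

## 4. An uncertainty principle for non-norms

In this section $E$ is a field and $a\in F^\times$ is not a norm. In particular $F\neq\mathbb C$. Let $W$ have rank $n$, and let $H=\mathrm U(W)=\mathrm U(W^a)$ act diagonally on $\Omega=\omega_W\otimes\overline{\omega_{W^a}}$.

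Let $e\in\mathfrak p(W)$ be nilpotent. By the classification of nilpotent orbits, $W$ is an orthogonal sum of Jordan blocks $W_i$. A block of size $k$ has a basis $v,ev,\dots,e^{k-1}v$ with $\langle e^pv,e^qv\rangle=0$ unless $p+q=k-1$. Define $\lambda:F^\times\to H$ on each block by
$$\lambda(r)e^pv=r^{2p-k+1}e^pv.$$
This is a Jacobson–Morozov cocharacter, and $\lambda(r)e\lambda(r)^{-1}=r^2e$. With $e_i=e|_{W_i}$, put
$$R=\exp\Bigl(\bigoplus_i j\,e_iF[e_i]\Bigr).$$
This is a unipotent subgroup of the centralizer $H_e$, normalized by $\lambda$.

**Lemma 2.** *Let $\ell\ne0$ be an $R$-invariant functional on $\Omega$. Suppose that $\ell\circ\Omega(\lambda(r))=\xi(r)\ell$ with $|\xi(r)|=|r|^c$. Then $c\ge0$.*

*Proof.* We use induction on $n$. If $e=0$, then $\lambda$ is trivial and $c=0$.

Otherwise let $W_1$ be a block of size $k\ge2$ with generator $v$. Put $X=Ee^{k-1}v$ and $W'=(X+Ev)^\perp\cong X^\perp/X$. The operator induced by $e$ on $W'$ has the same blocks, except that the first is shortened by two. Let $R',\lambda',\Omega'$ be the corresponding objects for $W'$.

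Write the stabilizer of $X$ as $(\mathrm{GL}(X)\times\mathrm U(W'))\ltimes N_X$. Then $\lambda(r)=(r^{k-1},\lambda'(r))$. The group $R$ lies in $\mathrm U(W')\ltimes N_X$ and projects onto $R'$.

Using the mixed model for both factors, we have $\Omega=\mathcal S(E^2,\Omega')$, with the following standard formulas.

- An element $(z,h')\in E^\times\times\mathrm U(W')$ sends $\phi(x)$ to $|z|_E\,\Omega'(h')\phi(z^\tau x)$. The factors $\mu(z)$ and $\overline{\mu(z)}$ cancel.
- An element of $N_X$ sends $\phi(x)$ to $C(x)\phi(x)$, where $C$ is a smooth family of operators with $C(0)=1$.
- For $b\in F$, the element $1+jb\,e_1^{k-1}\in R$ multiplies $\phi(x_1,x_2)$ by $\psi\bigl(b_0b\,(x_1x_1^\tau-a\,x_2x_2^\tau)\bigr)$, for a fixed $b_0\in F^\times$.

Since $a$ is not a norm, the form $x_1x_1^\tau-a\,x_2x_2^\tau$ is anisotropic. Hence $\ell$ is supported at $x=0$.

Let $m$ be the order of $\ell$ at $x=0$. It is finite because $\ell$ is tempered, and it is $0$ in the $p$-adic case. On functions vanishing to order $m$, the functional $\ell$ induces a nonzero functional on $\mathcal P_m\otimes\Omega'$. Here $\mathcal P_m$ is the space of complex-valued homogeneous polynomials of degree $m$ on the real space $E^2$, and $\mathcal P_0=\mathbb C$.

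The group $N_X$ acts trivially on $\mathcal P_m\otimes\Omega'$, and $\lambda(r)$ acts by $|r|^{2(k-1)}r^{m(k-1)}\,\Omega'(\lambda'(r))$. Fixing a suitable element of $\mathcal P_m$ gives a nonzero $R'$-invariant eigenfunctional on $\Omega'$ with exponent $c-(k-1)(m+2)$. This exponent is nonnegative by induction, so $c\geq 0$. ∎

Let $\mathfrak p^0\subset\mathfrak p(W)$ be the trace zero subspace, of dimension $N=n^2-1$. Let $\mathcal N$ be its nilpotent cone. The quadratic form $Q(y)=\operatorname{tr}(y^2)$ is nondegenerate on $\mathfrak p^0$ and vanishes on $\mathcal N$. It defines a Fourier transform on $\mathcal S(\mathfrak p^0,\Omega)$, acting only in the variable $y$.

**Proposition 3.** *Let $n\ge2$. If $T\in\mathcal D(\mathfrak p^0,\Omega)^H$ and its Fourier transform are both supported in $\mathcal N$, then $T=0$.*

*Proof.* Let $\mathcal E$ be the space of such $T$, and suppose that $\mathcal E\ne0$. Put $(D_rf)(y)=f(r^{-2}y)$.

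*Step 1. There is a nonzero $T\in\mathcal E$ with*
$$T\circ D_r=\nu(r)T,\qquad |\nu(r)|=|r|^b,\qquad b\ge N. \tag{3}$$

Suppose that $F$ is $p$-adic. Every $T\in\mathcal E$ is fixed by the multiplication operators $\psi(cQ)$, $c\in F$, and by their Fourier conjugates. These unitary operators represent the upper and lower unipotent subgroups in the projective Weil representation of $\mathrm{SL}_2(F)$ attached to $Q$. Those subgroups generate $\mathrm{SL}_2(F)$. So the unitary dilation $|r|^{-N}D_r$ is a product of such operators, up to a scalar of modulus one. This gives (3) with $b=N$.

Suppose that $F=\mathbb R$. Let $\mathsf e$ be multiplication by $Q$, let $\mathsf h$ be the Euler operator plus $N/2$, and let $\mathsf f$ be the multiple of the Laplacian of $Q$ that completes an $\mathfrak{sl}_2$-triple. These operators preserve $\mathcal E$. Both $\mathsf e$ and $\mathsf f$ are locally nilpotent on $\mathcal E$, because tempered distributions have finite order. Choose $T_0\ne0$ in $\mathcal E$ with $\mathsf eT_0=0$, and $m$ with $\mathsf f^{m+1}T_0=0$. Then
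$$0=\mathsf e^{m+1}\mathsf f^{m+1}T_0=(m+1)!\;\mathsf h(\mathsf h-1)\cdots(\mathsf h-m)T_0.$$
So $\mathsf h$ has an eigenvector in $\mathcal E$ with eigenvalue $i\ge0$. It satisfies (3) with $b=N+2i$.

*Step 2. For this $T$ we have $b\le n^2-n$.*

There are finitely many nilpotent orbits. Choose one, $\mathcal O=H\cdot e$, that is open in $\operatorname{supp}T$. Work on the open set obtained by removing the other orbits of $\operatorname{supp}T$. This set is stable under $H$ and under scaling by squares.

Let $k$ be the transversal order of $T$ along $\mathcal O$. It is finite, and it is $0$ in the $p$-adic case. Let $\mathcal P$ be the space of homogeneous polynomials of degree $k$ on the normal space $\mathfrak p^0/T_e\mathcal O$, with $\mathcal P=\mathbb C$ if $k=0$. A test function $f$ vanishing to order $k$ along $\mathcal O$ has a leading term $[f]\in\mathcal P\otimes\Omega$ at $e$.

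The orbit $\mathcal O$ has an invariant measure. By Frobenius reciprocity there is a nonzero $H_e$-invariant functional $\Lambda$ on $\mathcal P\otimes\Omega$ such that
$$T(f)=\int_{H/H_e}\Lambda([h^{-1}f])\,dh$$
for all compactly supported $f$ vanishing to order $k$ along $\mathcal O$.

The operator $\Sigma_r=\lambda(r)^{-1}D_r$ is given by
$$(\Sigma_rf)(y)=\Omega(\lambda(r))^{-1}f\bigl(r^{-2}\lambda(r)y\lambda(r)^{-1}\bigr).$$
It fixes the point $e$, so it acts on $\mathcal P\otimes\Omega$. The invariant measure on $\mathcal O$ satisfies $\int\varphi(r^{-2}y)\,dy=|r|^{\dim\mathcal O}\int\varphi(y)\,dy$. Since $h^{-1}D_r=\Sigma_r\,(h\lambda(r)^{-1})^{-1}$, we get
$$T(D_rf)=|r|^{\dim\mathcal O}\int_{H/H_e}\Lambda(\Sigma_r[h^{-1}f])\,dh.$$
Therefore
$$\Lambda\circ\Sigma_r=\nu(r)\,|r|^{-\dim\mathcal O}\Lambda. \tag{4}$$

By $\mathfrak{sl}_2$-theory, the weights of $\lambda$ on the normal space are nonpositive. So the eigenvalues of $\Sigma_r$ on $\mathcal P$ have the form $r^{-c_1}$ with $c_1\ge0$.

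The split solvable group generated by $R$ and the $\Sigma_r$ preserves a complete flag $(\mathcal P^i)$ in $\mathcal P$. The group $R$ acts trivially on its successive quotients. Take the least $i$ such that $\Lambda$ is nonzero on $\mathcal P^i\otimes\Omega$. Then $\Lambda$ induces a nonzero $R$-invariant functional on $(\mathcal P^i/\mathcal P^{i-1})\otimes\Omega\cong\Omega$. By (4), it is an eigenfunctional for $\lambda$ with exponent
$$c=\dim\mathcal O-b-c_1.$$
Lemma 2 gives $c\ge0$. Hence $b\le\dim\mathcal O\le n^2-n$.

Since $n\geq2$, we have $n^2-n<N$. This contradicts (3). ∎

## 5. The linear theorem

We use the following known result.

**Theorem 4** ([AGRS]; [S, Theorem D″]; [SZ1, Theorem 2.1]). *Let $W$ be skew-Hermitian over $E$, and let $\delta$ be an anti-isometry of $W$. Every $\mathrm U(W)$-invariant functional on $\mathcal S(\mathfrak p(W)\times W)$ is invariant under $(y,u)\mapsto(\delta y\delta^{-1},-\delta u)$.*

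The cited statements use the Lie algebra variable $jy$ in place of $y$.

Let $s\in\mathfrak p(V)$ be semisimple and let $a\in F[s]^\times$. Let $H_s$ and $\mathfrak p_s$ be the centralizers of $s$ in $\mathrm U(V)$ and in $\mathfrak p(V)$. The group $H_s$ also preserves the form of $V^a$, so it acts diagonally on $\Omega=\omega_V\otimes\overline{\omega_{V^a}}$.

Let $\Gamma_s$ be the set of anti-isometries $V\to V^a$ commuting with $s$. For $\alpha\in\Gamma_s$, the map $a\alpha$ is an anti-isometry $V^a\to V$. We obtain a symmetry of $\mathfrak p_s$,
$$\mathbf t_\alpha=\bigl(z\mapsto\alpha z\alpha^{-1},\ t_{\alpha,a\alpha}\bigr).$$
Its square acts on $\mathfrak p_s$ as the element $a\alpha^2\in H_s$. By (2), its action on invariant functionals does not depend on $\alpha\in\Gamma_s$.

**Theorem 5.** *If $\Gamma_s$ is empty, then $\mathcal D(\mathfrak p_s,\Omega)^{H_s}=0$. Otherwise every element of this space is fixed by $\mathbf t_\alpha$.*

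*Proof.* *Reduction to $s=0$.* Write $F[s]=\prod F_i$ as a product of fields. Correspondingly $V=\bigoplus V_i$ and $a=(a_i)$. Each $V_i$ carries a unique skew-Hermitian form over $E\otimes F_i$ whose trace to $E$ is the given form. We have
$$H_s=\prod\mathrm U(V_i),\qquad \mathfrak p_s=\bigoplus\mathfrak p(V_i),$$
and $\Gamma_s$ is the product of the sets of anti-isometries $V_i\to V_i^{a_i}$.

By (W1) and (W2), both $\Omega$ and $t_{\alpha,a\alpha}$ are tensor products of the corresponding objects for the $V_i$. Fixing test functions in all factors but one, we see that the theorem for $(V,s,a)$ follows from the theorem for the triples $(V_i,0,a_i)$. If $s\notin F$, every $V_i$ has smaller rank than $V$.

It remains to treat $s=0$ and $a\in F^\times$. We use induction on the rank $n$, over all local fields of characteristic zero simultaneously. Write $H=\mathrm U(V)$, $\mathfrak p=\mathfrak p(V)$ and $\mathcal D=\mathcal D(\mathfrak p,\Omega)^H$.

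*Case 1: $a=cc^\tau$ is a norm.* Multiplication by $c$ is an isometry $V^a\to V$ commuting with $H$. Take $\alpha=c^{-1}\delta$, with $\delta$ as in §2. The isometry carries the pair $(\alpha,a\alpha)$ to $(\delta,\delta)$. So we may assume that $a=1$ and
$$t(\phi\otimes\overline{\phi'})=A\phi'\otimes\overline{A\phi},\qquad A^2=1.$$
The map sending $\phi\otimes\overline{\phi'}$ to the function $u\mapsto(\rho_V(u)\phi,\phi')$ is an $H$-equivariant isomorphism $\Omega\cong\mathcal S(V)$. Moreover
$$(\rho_V(u)A\phi',A\phi)=(\phi,\rho_V(\delta u)\phi')=(\rho_V(-\delta u)\phi,\phi').$$
Thus $t$ becomes the substitution $u\mapsto-\delta u$, and Theorem 4 applies.

*Case 2: $a$ is not a norm and $n=1$.* The compact group $H$ acts trivially on $\mathfrak p$. So $\mathcal D=0$ by (W4).

*Case 3: $a$ is not a norm and $n\ge2$.* Put $\mathcal D^-=\mathcal D$ if $\Gamma_0$ is empty. Otherwise put $\mathcal D^-=\{T-T\circ\mathbf t_\alpha:T\in\mathcal D\}$. We must show that $\mathcal D^-=0$.

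Let $s\in\mathfrak p\smallsetminus F$ be semisimple. The theorem holds for $(V,s,a)$ by induction. Apply Lemma 1 to the slice $\gamma(z)=s+z$ on $\mathfrak p_s$, with $M=H_s$.

- If $\Gamma_s$ is empty, then $T^\flat=0$ for all $T\in\mathcal D$.
- Otherwise choose $\alpha\in\Gamma_s\subset\Gamma_0$. Then $(T-T\circ\mathbf t_\alpha)^\flat=T^\flat-T^\flat\circ\mathbf t_\alpha=0$.

In both cases, no element of $\mathcal D^-$ has $s$ in its support. The closure of an orbit in $\mathfrak p$ contains the semisimple parts of its elements. Hence every element of $\mathcal D^-$ is supported in $F\oplus\mathcal N\subset F\oplus\mathfrak p^0$.

The Fourier transform along $\mathfrak p^0$ commutes with $H$ and with $\mathbf t_\alpha$, because these preserve $Q$. So it preserves $\mathcal D^-$. For $T\in\mathcal D^-$ and $f_0\in\mathcal S(F)$, Proposition 3 therefore applies to the functional $f\mapsto T(f_0\otimes f)$. Hence $T=0$. ∎

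## 6. Distributions on the group

Put $L=E\otimes K$, and extend $\tau$ and all anti-isometries $K$-linearly. Write $K=F\oplus F\kappa$ with $\kappa^2\in F^\times$, and put $\iota=j\kappa$. Then
$$L=E\oplus E\iota,\qquad\iota^\tau=-\iota,\qquad d:=\iota^2\in F^\times.$$

Suppose that $V_K\cong V'_K$. Let $Z$ be the variety of isometries $V'_K\to V_K$. The group $\mathbf H=\mathrm U(V)\times\mathrm U(V')$ acts on $Z$ by $g\mapsto hgh'^{-1}$, and it acts on $\Omega=\omega_V\otimes\overline{\omega_{V'}}$.

Any anti-isometries $\alpha:V\to V'$ and $\alpha':V'\to V$ define a symmetry
$$\mathbf t=(\sigma,t_{\alpha,\alpha'}),\qquad\sigma(g)=\alpha'g^{-1}\alpha^{-1}.$$
By (2), changing $(\alpha,\alpha')$ composes $\mathbf t$ with an element of $\mathbf H$. So the action of $\mathbf t$ on invariant functionals does not depend on this choice.

**Theorem 6.** *If $V\not\cong V'$, then $\mathcal D(Z,\Omega)^{\mathbf H}=0$. If $V\cong V'$, every element of this space is fixed by $\mathbf t$.*

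*Proof.* Let $\mathcal D^-$ be the whole space in the first case, and the space of differences $T-T\circ\mathbf t$ in the second. Suppose that $\mathcal D^-\neq0$.

*Step 1: a chart.* Write $g\in Z$ as $g_1+\iota g_2$ with $g_1,g_2\in\operatorname{Hom}_E(V',V)$. Let $Z^\circ$ be the open invariant set where $g_1$ is invertible.

For $r\in F$ with $dr^2\ne1$, put $\zeta=(1+\iota r)/(1-\iota r)$. Then $\zeta^\tau=\zeta^{-1}$, so multiplication by $\zeta$ preserves $Z$ and commutes with $\mathbf H$ and $\sigma$. It therefore preserves $\mathcal D^-$.

We have $\zeta g\in Z^\circ$ exactly when
$$\det\bigl((1+dr^2)g_1+2dr\,g_2\bigr)\in E^\times.$$
At $r=\iota^{-1}$, this polynomial in $r$ takes the value $\det(2g)\in L^\times$. So it is nonzero in each field factor of $E$, and $\zeta g\in Z^\circ$ for all but finitely many $r\in F$. Thus some element of $\mathcal D^-$ has a support $C$ that meets $Z^\circ$.

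Write $g\in Z^\circ$ as $g=(1+\iota y)\eta$, with $\eta=g_1$ and $y=g_2g_1^{-1}$. Expanding $\langle gu,gv\rangle$ for $u,v\in V'$ shows that $g$ is an isometry if and only if
$$y\in\mathfrak p(V),\qquad\text{and}\qquad \eta:V'\to V^{1-dy^2}\ \text{is an isometry}.$$
So $g\mapsto y$ is a $\mathrm U(V)$-equivariant submersion whose fibres are the $\mathrm U(V')$-orbits. Its image is
$$Y=\{y\in\mathfrak p(V):1-dy^2\text{ is invertible and }V^{1-dy^2}\cong V'\}.$$

The semisimple part $s$ of any $y\in Y$ is a limit of conjugates of $y$, and $1-ds^2$ is invertible. The isometry class of a nondegenerate form is locally constant, so $s\in Y$. The image of $C\cap Z^\circ$ is closed in $Y$ and invariant under conjugation. Hence $C$ contains a point
$$g_0=(1+\iota s)\eta\qquad\text{with $s$ semisimple.}$$

*Step 2: a slice at $g_0$.* Put $a=1-ds^2=(1+\iota s)(1-\iota s)$. Let
$$M=\{(h,\eta^{-1}h\eta):h\in H_s\}\subset\mathbf H.$$
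The isometry $\eta$ identifies $\Omega|_M$ with the representation $\omega_V\otimes\overline{\omega_{V^a}}$ of §5. For $z\in\mathfrak p_s$, put
$$\gamma(z)=(1+\iota z)(1-\iota z)^{-1}(1+\iota s)\,\eta.$$
This is an $M$-equivariant rational map to $Z$, with $\gamma(0)=g_0$.

To first order in $z$, we have $\gamma(z)=\bigl(1+2dsz+\iota(s+2z)\bigr)\eta$. So its $y$-coordinate is $s+2az+O(z^2)$. The space $\mathfrak p_s$ is complementary to the tangent space of the orbit of $s$, and $a$ is invertible. Thus $\gamma$ is transversal at $0$, and Lemma 1 applies.

If $\Gamma_s$ is empty, Theorem 5 gives $T^\flat=0$ for every invariant $T$. This contradicts $g_0\in C$.

Otherwise let $\alpha\in\Gamma_s$. Then $V\cong V^a\cong V'$, and we may compute $\mathbf t$ using the anti-isometries $\eta^{-1}\alpha:V\to V'$ and $a\alpha\eta:V'\to V$. Under the identification above, their transposition operator is $t_{\alpha,a\alpha}$. Put $z'=\alpha z\alpha^{-1}$. Since $\alpha\iota=-\iota\alpha$ and $\alpha s=s\alpha$,
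$$\begin{aligned}
\sigma(\gamma(z))&=a\alpha\,(1+\iota s)^{-1}(1-\iota z)(1+\iota z)^{-1}\alpha^{-1}\eta\\
&=a(1-\iota s)^{-1}(1+\iota z')(1-\iota z')^{-1}\eta\\
&=\gamma(z').
\end{aligned}$$
So $\mathbf t$ induces exactly $\mathbf t_\alpha$ on the slice. Lemma 1 and Theorem 5 give $(T-T\circ\mathbf t)^\flat=0$ for every invariant $T$. This again contradicts $g_0\in C$. ∎

## 7. Proof of Theorem A

Let $V$ and $V'$ occur in the sum. Identify $V_K$ and $V'_K$ with $(V_0)_K$, so that $Z=G$. Let $\ell$ and $\ell'$ be nonzero invariant functionals on $\Pi\otimes\omega_V$ and $\Pi\otimes\omega_{V'}$. We must show that $V\cong V'$, and that $\ell$ and $\ell'$ are proportional when $V'=V$.

Define $P_\ell:\mathcal S(G,\omega_V)\to\Pi^\vee$ by
$$\langle P_\ell f,v\rangle=\int_G\ell(\Pi(x)v\otimes f(x))\,dx.$$
For archimedean $F$ we use here that $\mathcal S(G)$ maps the continuous dual of $\Pi$ into $\Pi^\vee$; see [SZ2]. Continuity of $P_\ell$ then follows from the closed graph theorem.

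The map $P_\ell$ is invariant under the left action of $\mathrm U(V)$. It intertwines right translation with $\Pi^\vee$, and it determines $\ell$. Its image is dense, and is all of $\Pi^\vee$ in the $p$-adic case. Define $P_{\ell'}$ in the same way.

Let $\delta$ be an involutive anti-isometry of $V'$, implemented by $A$ with $A^2=1$. Write $g^\delta=\delta g\delta$. The element $g^\delta$ is conjugate to $g^{-1}$ [MVW, Proposition 4.I.2]. By Harish-Chandra's regularity theorem, the twist of $\Pi^\vee$ by $\delta$ has the same character as $\Pi$, and so is isomorphic to $\Pi$. Hence there is a nondegenerate continuous bilinear form $\beta$ on $\Pi^\vee$ with $\beta(gv,g^\delta w)=\beta(v,w)$.

For $f\in\mathcal S(G,\omega_V)$ and $f'\in\mathcal S(G,\omega_{V'})$, put
$$(f\star f')(g)=\int_Gf(gx)\otimes\overline{Af'(x^\delta)}\,dx\ \in\Omega.$$
The bilinear form $\beta(P_\ell f,P_{\ell'}f')$ is unchanged when $f$ and $f'$ are right translated by $g$ and $g^\delta$. By uniqueness of Haar measure, there is a unique functional $T$ on $\mathcal S(G,\Omega)$ with
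$$T(f\star f')=\beta(P_\ell f,P_{\ell'}f').$$
It is nonzero. It is $\mathbf H$-invariant, because (W3) gives $(hf)\star(h'f')=(h,h'^\delta)(f\star f')$. Theorem 6 now implies $V\cong V'$.

Next let $V'=V$, and compute $\mathbf t$ using $(\delta,\delta)$. Then
$$\mathbf t(f\star f')(g)=\int_Gf'(x^\delta)\otimes\overline{Af\bigl((g^\delta)^{-1}x\bigr)}\,dx=(f'\star f)(g),$$
by the substitution $x\mapsto(gx)^\delta$. Theorem 6 therefore gives
$$\beta(P_\ell f,P_{\ell'}f')=\beta(P_\ell f',P_{\ell'}f).$$
If $P_\ell f=0$, then $P_{\ell'}f$ is orthogonal to the image of $P_\ell$, and so vanishes. Thus $\ker P_\ell\subset\ker P_{\ell'}$.

By Schur's lemma, $P_{\ell'}$ is a multiple of $P_\ell$. In the archimedean case, apply Schur's lemma to the Harish-Chandra module of $\Pi^\vee$, and use the density of the functions that are right finite under a maximal compact subgroup. Hence $\ell'$ is a multiple of $\ell$. ∎

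## 8. Proof of Theorem B

Let $V=\bigoplus V(\chi_i)$ and $H=\mathrm U(V)\subset G=\mathrm{GL}_n(\mathbb C)$. By Theorem A it suffices to construct one nonzero invariant functional on $\Pi\otimes\omega_V$. We start from an open orbit, as in the Mackey-theoretic analysis of [GGP]. We then use Bernstein's meromorphic continuation, in the manner of [GSS].

Choose a basis adapted to the lines $V(\chi_i)$, so that $H=\{h:hJh^*=J\}$ for a diagonal sign matrix $J$. Let $B$ be the upper triangular subgroup, $\Delta_B$ its modulus character, and $\chi=\bigotimes\chi_i$. Functionals on $\Pi$ correspond to generalized functions on $G$ transforming on the left under $B$ by $\chi'=\chi^{-1}\Delta_B^{1/2}$.

Let $p(g)$ be the product of the squares of the $n$ lower right principal minors of $gJg^*$. This is a nonnegative real polynomial. It satisfies $p(bgh)=\nu(b)p(g)$ for a positive character $\nu$ of $B$.

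By Gram–Schmidt, $U=BH$ is the set where these minors have the same signs as those of $J$. So $U$ is a connected component of $\{p\ne0\}$. Each $g\in U$ is uniquely $b(g)h(g)$, where $b(g)\in B$ has positive diagonal and $h(g)\in H$. Both factors are analytic semialgebraic functions of $g$.

Realize $\omega_V$ on $\mathcal S(\mathbb R^n)$. By (W1) and the choice of $V$, there is a Hermite function $\phi_0$ on which $B\cap H=\mathrm U(1)^n$ acts by $\chi^{-1}$. Hence
$$k(bh,x)=\chi'(b)\,\overline{(\omega_V(h^{-1})\phi_0)(x)}$$
is a well-defined analytic function on $U\times\mathbb R^n$. The pairing $k(g,\phi)=\int k(g,x)\phi(x)\,dx$ satisfies
$$k(bgh,\phi)=\chi'(b)\,k(g,\omega_V(h)\phi). \tag{5}$$

The usual formula for the metaplectic action on a Gaussian gives
$$(\omega_V(h)\phi_0)(x)=c(h)P(h,x)e^{q(h,x)}.$$
Here $P$ and $q$ are polynomials in $x$. Their coefficients, and also $c(h)^2$, are rational in the real coordinates of $h$. So the logarithmic derivatives of $k$ lie in a finite extension of the field of rational functions in $(g,x)$. All derivatives of $k$ therefore span a finite-dimensional space over that field.

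An analytic function on a connected open set with this property generates a holonomic module over the Weyl algebra [SST, §1.4]. By Bernstein's theorem [B], there are a nonzero polynomial $\mathsf b(s)$ and a differential operator $D(s)$, with coefficients polynomial in $(s,g,x)$, such that
$$D(s)(p^{s+1}k)=\mathsf b(s)\,p^sk\qquad\text{on }U\times\mathbb R^n. \tag{6}$$

Let $k_s$ be $p^sk$, extended by zero to $G\times\mathbb R^n$. On the intersection of $U$ with a compact subset of $G$, Łojasiewicz's inequality bounds $b(g)^{\pm1}$, $h(g)^{\pm1}$ and each of their derivatives by a constant times a power of $p^{-1}$. Since $\omega_V$ has moderate growth, the same holds for each derivative of $k$, uniformly in $x$.

So for $\operatorname{Re}s$ large, $k_s$ has any prescribed number of continuous derivatives, and (6) holds on all of $G\times\mathbb R^n$. Iterating (6) continues $k_s$ meromorphically to $s\in\mathbb C$, as a separately continuous bilinear form on $C_c^\infty(G)\times\mathcal S(\mathbb R^n)$.

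The family $k_s$ is not identically zero, and it satisfies (5) with $\chi'\nu^s$ in place of $\chi'$. Its leading Laurent coefficient at $s=0$ is therefore nonzero and satisfies (5). This coefficient defines a nonzero $H$-invariant functional on $\Pi\otimes\omega_V$. ∎

## References

[AG] A. Aizenbud, D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009).

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, *Multiplicity one theorems*, Ann. of Math. 172 (2010).

[B] J. Bernstein, *The analytic continuation of generalized functions with respect to a parameter*, Funct. Anal. Appl. 6 (1972).

[CG] R. Chen, W. T. Gan, *Twisted Gan–Gross–Prasad conjecture for certain tempered L-packets*, arXiv:2205.06775.

[GGP] W. T. Gan, B. H. Gross, D. Prasad, *Twisted GGP problems and conjectures*, Compos. Math. 159 (2023), arXiv:2204.10108.

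[GSS] D. Gourevitch, S. Sahi, E. Sayag, *Invariant functionals on Speh representations*, Transform. Groups 20 (2015).

[HKS] M. Harris, S. Kudla, W. Sweet, *Theta dichotomy for unitary groups*, J. Amer. Math. Soc. 9 (1996).

[Ku] S. Kudla, *Splitting metaplectic covers of dual reductive pairs*, Israel J. Math. 87 (1994).

[Le1] N. H. Le, *The local twisted Gan–Gross–Prasad conjecture for GL(V)/U(V)*, arXiv:2504.21002.

[Le2] N. H. Le, *The local twisted Gan–Gross–Prasad conjecture for $\mathrm U(V_K)/\mathrm U(V)$*, arXiv:2511.01301.

[Me] D. Mezer, *Multiplicity one theorems over positive characteristic*, arXiv:2010.16112.

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291, 1987.

[SST] M. Saito, B. Sturmfels, N. Takayama, *Gröbner Deformations of Hypergeometric Differential Equations*, Springer, 2000.

[S] B. Sun, *Multiplicity one theorems for Fourier–Jacobi models*, Amer. J. Math. 134 (2012), arXiv:0903.1417.

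[SZ1] B. Sun, C.-B. Zhu, *Multiplicity one theorems: the Archimedean case*, Ann. of Math. 175 (2012), arXiv:0903.1413.

[SZ2] B. Sun, C.-B. Zhu, *A general form of Gelfand–Kazhdan criterion*, Manuscripta Math. 136 (2011).

[VGK] *Vector-valued Gelfand–Kazhdan criterion*, arXiv:2601.23199 (2026).
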